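\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\scalar}[1]{\left\langle #1 \right\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{On the mean-width of isotropic convex bodies and the Gaussian behaviour of log-concave measures in spaces of finite cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a normed space $X$, let $k(X)$ be the largest $k$ such that $X$ contains a $2$-isomorphic copy of $\ell_\infty^k$, and set $q(X)=1+\log k(X)$. We prove that a centered log-concave vector in a finite-dimensional space $X$ and the Gaussian vector with the same covariance have the same expected norm, up to a factor $C\sqrt{q(X)}$. This is optimal in both directions for every individual space $X$. Consequently, if the unit ball $K$ of $X$ is in isotropic position, then
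\[
M^*(K)\le C\sqrt{n\,q(X^*)}\,L_K ,\qquad M(K)M^*(K)\le C\sqrt{q(X)\,q(X^*)} .
\]
Thus copies of $\ell_\infty^k$ and complemented copies of $\ell_1^k$ are the only source of the logarithms in the known estimates. In particular, the factor $\log n$ in E.~Milman's mean-width bound can be removed, as he expected. The $MM^*$ bound can be exponentially smaller than the $K$-convexity constant. We also show that an $n$-dimensional space with no well-complemented $\ell_1^k$ or $\ell_\infty^k$ has a $C\log k$-complemented Euclidean subspace of dimension at least $cn^{c/\log k}$, and we find the optimal bound on the volume ratio in terms of the Gaussian cotype $2$ constant.
\end{abstract}

\section{Introduction}

We equip $\R^n$ with its standard scalar product and Euclidean norm $|\cdot|$. A log-concave probability measure is called isotropic if it is centered and has identity covariance. A convex body $K$ is called isotropic if it has volume one and the uniform probability measure on $K/L_K$ is isotropic for some $L_K>0$. By the solution of the Slicing Problem, due to Klartag and Lehec \cite{KL}, one has $L_K\simeq1$. The letters $c,C,C'$ stand for positive universal constants, and $A\simeq B$ means $cB\le A\le CB$.

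If $K$ is origin-symmetric, $X_K=(\R^n,\norm{\cdot}_K)$ is the normed space with unit ball $K$. Its dual norm is the support function $h_K$. We write $M(K)$ and $M^*(K)$ for the averages of $\norm{\cdot}_K$ and $h_K$ over the Euclidean unit sphere of the linear hull of $K$. The classical way to bound these parameters goes through $\Rad(X)$, the norm of the Rademacher projection on $L^2(X)$, also called the $K$-convexity constant. Figiel and Tomczak-Jaegermann \cite{FT} showed that some linear image of $K$ satisfies $MM^*\le C\Rad(X_K)$, and Pisier showed that $\Rad(X_K)\le C\log(1+n)$; see \cite{PisierBook}.

Our estimates involve a different parameter. For a non-zero real normed space $X$, put
\[
k(X):=\sup\{k\;;\;X\text{ has a subspace $2$-isomorphic to }\ell_\infty^k\},\qquad q(X):=1+\log k(X).
\]
By the Maurey--Pisier theorem \cite{MaP}, $q(X)<\infty$ exactly when $X$ has finite cotype. If $C_a(X)$ denotes the Rademacher cotype $a$ constant, then
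\begin{equation}\label{eq:q}
q(X)\le1+\log\dim X,\quad q(X)\le1+a\log(2C_a(X)),\quad q(X)+q(X^*)\le C\Rad(X)^2 .
\end{equation}
The first two bounds are immediate. The third holds because $\Rad$ is self-dual, does not increase on subspaces, and $\Rad(\ell_\infty^k)\simeq\sqrt{\log(1+k)}$.

\subsection{Mean Width and Mean Norm in Isotropic Position}

E.~Milman \cite{EM} proved that an origin-symmetric isotropic convex body satisfies
\begin{equation}\label{eq:EM}
M^*(K)\le C\sqrt n\,\Rad(X_K)\log(1+n)\,L_K .
\end{equation}
He expected the factor $\log(1+n)$ to be superfluous, and the geometric factor $\Rad(X_K)$ to remain in some form.

The worst case over all bodies was determined recently. Bizeul and Klartag \cite{BK} and Bizeul \cite{B} proved, respectively, that $M(K)\le C\sqrt{\log(1+n)/n}$ and $M^*(K)\le C\sqrt{n\log(1+n)}$. In this form both results use Letwin's third-moment estimate \cite{Le}; see also \cite{BP,PP}. These bounds do not depend on the geometry of $K$. As far as we know, a bound $M^*(K)=O(\sqrt n)$ in isotropic position was not available even when $\Rad(X_K)$ is bounded. We show that it holds under a much weaker, one-sided assumption.

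\begin{thm}\label{thm:M}
Every origin-symmetric isotropic convex body $K$ in $\R^n$ satisfies
\[
M^*(K)\le C\sqrt{n\,q(X_K^*)}\,L_K\le C'\sqrt n\,\Rad(X_K)\,L_K,\qquad M(K)\le\frac{C}{L_K}\sqrt{\frac{q(X_K)}{n}} .
\]
In particular, $M(K)M^*(K)\le C\sqrt{q(X_K)\,q(X_K^*)}$.
\end{thm}

By \eqref{eq:q}, this contains \eqref{eq:EM} and the two worst-case bounds above. The estimates are sharp over the whole range of $q$. Indeed, for $2\le a\le\log n$ we have $q(\ell_a^n)\simeq a$, the isotropic multiple of $B_a^n$ has $M\simeq\sqrt{a/n}$, and the isotropic multiple of its polar has $M^*\simeq\sqrt{an}$. Cartesian products of these two examples show that the bound on $MM^*$ is also sharp in isotropic position.

For sections and projections, only the geometry of the section or projection matters. Let $G_{n,d}$ be the set of $d$-dimensional subspaces of $\R^n$, and let $P_F$ be the orthogonal projection onto $F$.

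\begin{thm}\label{thm:F}
For $K$ as above and every $F\in G_{n,d}$, $1\le d\le n$,
\[
M^*(P_FK)\le Cn\sqrt{\frac{q(X_{P_FK}^*)}{d}}\,L_K,\qquad M(K\cap F)\le\frac C{L_K}\sqrt{\frac{q(X_{K\cap F})}{d}} .
\]
\end{thm}

Theorem \ref{thm:M} is the case $d=n$. For each $d$, coordinate projections of the cross-polytope and coordinate sections of the cube attain these bounds up to constants.

\subsection{Arbitrary Log-Concave Measures}

The preceding theorems follow from our main result, in which the measure and the norm are unrelated. We write $G$ for a standard Gaussian vector in $\R^n$, and $G_F$ for a standard Gaussian vector in a Euclidean space $F$.

\begin{thm}\label{thm:main}
Let $\mu$ be an isotropic log-concave probability measure on $\R^n$, and let $X=(\R^n,\norm{\cdot})$ be any normed space. Then
\begin{equation}\label{eq:main}
\frac{c}{\sqrt{q(X)}}\,\E\norm G\le\int\norm x\,d\mu(x)\le C\sqrt{q(X)}\,\E\norm G .
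\end{equation}
Moreover, for every non-zero subspace $F$ of $X$,
\begin{equation}\label{eq:mainF}
\E\norm{G_F}\le C\sqrt{q(F)}\int\norm x\,d\mu(x).
\end{equation}
\end{thm}

With $\log n$ in place of $q(X)$, the upper bound in \eqref{eq:main} is due to Eldan and Lehec \cite{EL} and the lower bound to Bizeul and Klartag \cite{BK}, again in combination with \cite{Le}. For product measures, a dimension-free comparison under finite cotype goes back to Maurey and Pisier \cite{MaP}. Theorem \ref{thm:main} shows that log-concavity can replace independence there.

\begin{cor}\label{cor:opt}
Let $X$ be any non-zero Banach space. Let $\xi$ range over the non-zero centered log-concave vectors in finite-dimensional subspaces of $X$, and let $G_\xi$ be the centered Gaussian vector with the covariance of $\xi$. Then
\[
\sup_\xi\frac{\E\norm{G_\xi}}{\E\norm\xi}\simeq\sup_\xi\frac{\E\norm\xi}{\E\norm{G_\xi}}\simeq\sqrt{q(X)} .
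\]
Each supremum is finite if and only if $X$ has finite cotype.
\end{cor}

The upper bounds are \eqref{eq:main}, applied in the linear span of the support of $\xi$. For the lower bounds, take independent uniform coordinates, respectively independent two-sided exponential coordinates, in a copy of $\ell_\infty^k$. These two product measures are therefore extremal, up to constants, in every Banach space.

\subsection{Covering Estimates}

Sudakov's inequality and its dual (see \cite{PisierBook}), together with Theorem \ref{thm:M} and $L_K\simeq1$, give the following bounds on covering numbers.

\begin{cor}
For every origin-symmetric isotropic convex body $K$ in $\R^n$ and $t>0$,
\[
\log N(K,t\sqrt nB_2^n)\le\frac{Cn\,q(X_K^*)}{t^2},\qquad\log N(\sqrt nB_2^n,tK)\le\frac{Cn\,q(X_K)}{t^2}.
\]
\end{cor}

So when $q(X_K)$ and $q(X_K^*)$ are bounded, the isotropic position is a $2$-regular $M$-position with no logarithmic loss.

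\subsection{Complemented Subspaces and Volume Ratio}

We give two applications whose statements involve no position. Lindenstrauss \cite{Li} asked whether every infinite-dimensional Banach space contains uniformly complemented copies of $\ell_p^k$, $k\ge1$, for some $p\in\{1,2,\infty\}$. Pisier proved this for spaces of non-trivial type \cite{P82} and disproved it in general \cite{P83}. His counterexample does not affect the finite-dimensional form of the question, for which we obtain a quantitative answer.

\begin{thm}\label{thm:comp}
Let $X$ be an $n$-dimensional normed space, and put $\bar q=\max(q(X),q(X^*))$. Then $X$ has a $2$-Euclidean subspace of dimension at least $cn^{c/\bar q}$ which is $C\sqrt{q(X)q(X^*)}$-complemented. In particular, for each $k\ge2$ at least one of the following holds:
\begin{enumerate}
\item $X$ has a $2$-complemented subspace which is $2$-isomorphic to $\ell_1^k$ or to $\ell_\infty^k$;
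\item $X$ has a $C\log k$-complemented $2$-Euclidean subspace of dimension at least $cn^{c/\log k}$.
\end{enumerate}
\end{thm}

The spaces $\ell_a^n$ show that the exponent $c/\bar q$ has the right order. A recent preprint \cite{OAI} proves the cotype--cotype conjecture under the approximation property. That theorem bounds $\Rad(X)$ by a function of $\bar q$ for finite-dimensional $X$. Combined with \cite{FT}, it gives qualitative versions of Theorem \ref{thm:comp} and of the $MM^*$ estimate, the latter in the $\ell$-position. We do not use it, and our bounds cannot be obtained by estimating $\Rad(X)$: in Section \ref{sec:Kconv} we give spaces with $\Rad(X)\ge ce^{\bar q/2}$ and $\bar q$ arbitrarily large.

The volume ratio $\mathrm{vr}(X_K)$ is the minimum of $(\mathrm{Vol}(K)/\mathrm{Vol}(\mathcal E))^{1/n}$ over ellipsoids $\mathcal E\subset K$. The Gaussian cotype $2$ constant $C_2^\gamma(X)$ is the least $B$ such that $\sum\norm{x_i}^2\le B^2\,\E\norm{\sum g_ix_i}^2$ for all finite sequences in $X$, where the $g_i$ are independent standard Gaussians. Bourgain and V.~Milman \cite{BM} proved that the volume ratio is controlled by the cotype $2$ constant. V.~Milman and Pisier \cite{MiP} improved the bound to $C\,C_2^\gamma\log(2C_2^\gamma)$. We determine the optimal order.

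\begin{thm}\label{thm:vr}
Every finite-dimensional normed space $X$ satisfies
\[
\mathrm{vr}(X)\le C\,C_2^\gamma(X)\sqrt{\log(2C_2^\gamma(X))} ,
\]
and the two sides are of the same order for $X=\ell_\infty^n$.
\end{thm}

\subsection{Main Ingredient of Proof}

As in \cite{EL,BK}, we use Eldan's stochastic localization \cite{E} to represent $\mu$ by a Brownian martingale. Those papers control the operator norm of the covariance process or of its inverse. This is possible only up to time of order $1/\log n$, which accounts for the factor $\sqrt{\log n}$. We continue up to time of order $1/q(X)$. Exceptional directions do appear by then, but each fixed direction has a small expected component in them. The next theorem shows that such directions contribute little to the norm.

Let $F$ be a Euclidean space, and let $W$ be a Brownian motion in some $\R^N$ relative to a filtration $(\mathcal F_s)$, where $\mathcal F_0$ need not be trivial. A \emph{step process into $F$} is an adapted square-integrable family of random linear maps $U_s:\R^N\to F$ which is constant on each interval $[s_j,s_{j+1})$ of a finite deterministic partition of $[0,1)$. We write $I(U)=\int_0^1U_s\,dW_s$.

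\begin{thm}\label{thm:sparse}
Let $\norm\cdot$ be a norm on $F$, and let $0<\delta\le1$. Suppose a step process $U$ into $F$ satisfies $U_sU_s^*\le\Id$ almost surely and $\E\,U_sU_s^*\le\delta\,\Id$, for all $s$. Then
\[
\E\norm{I(U)}\le10\,\delta^{c/q(F)}\,\E\norm{G_F}.
\]
\end{thm}

For diagonal matrices with independent entries, not depending on $W$, this is essentially the key step in the Maurey--Pisier comparison; see \cite{MaP} and \cite[Proposition 9.14]{LT}. There one adds up about $1/\delta$ disjointly supported copies. Our matrices do not commute, so we add independent copies instead and control their overlap by a Poisson-type estimate.

\section{Preliminaries}

Inequalities between symmetric matrices are in the positive semi-definite order. For an operator $T$ between Euclidean spaces, $\norm T_p$ is its Schatten $p$-norm and $\norm T_{op}$ its operator norm. Standard facts used without a reference, such as the Dvoretzky--Milman theorem and the inequalities of Chevet and Kahane, can be found in \cite{AGM,PisierBook}.

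We use the theorem of Alon and V.~Milman \cite{AM}: among any $m$ unit vectors with $\E\norm{\sum\varepsilon_ix_i}\le B$, where the $\varepsilon_i$ are independent signs, there are at least $c\sqrt m/B$ which satisfy $\norm{\sum a_ix_i}\le CB\max|a_i|$ for all scalars $a_i$. The parameter $q(X)$ enters the proof of Theorem \ref{thm:main} only through the following consequence.

\begin{lem}\label{lem:growth}
For each finite-dimensional normed space $X$ there is a number $r=r(X)$ with $1\le r\le Cq(X)$ such that, for all $m\ge1$ and all i.i.d.\ symmetric integrable vectors $Y_i$ in $X$,
\[
\E\norm{Y_1}\le2m^{-1/r}\,\E\norm{Y_1+\dots+Y_m}.
\]
\end{lem}

\begin{proof}
Suppose that $m\ge8$, $\E\norm{Y_1}=1$ and $\E\norm{\sum_{i\le m}Y_i}<2$. We claim that $m\le(2k(X))^C$.

Put $\rho=\E_\varepsilon\norm{\sum\varepsilon_iY_i}$, so that $\E\rho<2$ and $\rho\ge\max_i\norm{Y_i}$. Let $u=\Pp(\norm{Y_1}\ge1/2)$, and note that $\E\norm{Y_1}1_{\{\norm{Y_1}\ge1/2\}}\ge1/2$. Considering the first index with $\norm{Y_i}\ge1/2$, we get
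\[
2>\E\max_i\norm{Y_i}\ge\frac12\sum_{i=0}^7(1-u)^i ,
\]
which forces $u>1/8$. So with probability greater than $1/16$, at least $m/16$ of the $Y_i$ have norm at least $1/2$. Also $\Pp(\rho>32)<1/16$. By the contraction principle, $X$ therefore contains at least $m/16$ unit vectors whose Rademacher average is at most $64$.

The Alon--Milman theorem now gives $s\ge c\sqrt m$ vectors of norm at least one with $\norm{\sum a_ix_i}\le D\max|a_i|$, where $D$ is universal. We reduce $D$ by James' blocking argument. Form $\lfloor\sqrt s\rfloor$ disjoint groups of $\lfloor\sqrt s\rfloor$ vectors. Either some group satisfies the upper estimate with constant $\sqrt D$, or each group has a signed sum of norm greater than $\sqrt D$, in which case we divide these sums by $\sqrt D$. Either way, $(s,D)$ is replaced by $(\lfloor\sqrt s\rfloor,\sqrt D)$. After a bounded number of steps $D\le4/3$. The triangle inequality then gives $\norm{\sum a_ix_i}\ge(2-D)\max|a_i|$, so the span is $2$-isomorphic to an $\ell_\infty$ space. This proves the claim.

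Hence there is an integer $2\le m_0\le(2k(X))^{C'}$ such that adding $m_0$ independent copies of any symmetric vector at least doubles its expected norm. Iterating this, and using that $\E\norm{Y_1+\dots+Y_m}$ is non-decreasing in $m$, we obtain the lemma with $r=\log_2m_0$.
\end{proof}

The next observation is well known; a version of it is used in \cite{EL}.

\begin{lem}\label{lem:replace}
Let $\Phi$ be a convex Lipschitz function on $F$, let $\Sigma\ge0$ be deterministic, and let $U$ be a step process into $F$. If $U_sU_s^*\le\Sigma$ almost surely for all $s$, then $\E\Phi(I(U))\le\E\Phi(\Sigma^{1/2}G_F)$. If $U_sU_s^*\ge\Sigma$ almost surely for all $s$, the reverse inequality holds.
\end{lem}

\begin{proof}
Each increment of $I(U)$ is Gaussian conditionally on the past. By Jensen's inequality, the mean of a convex function of a centered Gaussian vector increases with the covariance. Replace the increments one at a time, starting from the last, by independent Gaussian vectors of covariance $(s_{j+1}-s_j)\Sigma$.
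\end{proof}

We also need three results on log-concave measures. The first is due to Letwin \cite{Le}; see also \cite{CK} and the short proof in \cite[Appendix A]{B}.

\begin{thm}[Letwin]\label{thm:Letwin}
If $Y$ is an isotropic log-concave vector in $\R^n$ and $\theta\in\R^n$, then $\norm{\E[\scalar{Y,\theta}Y\otimes Y]}_2^2\le8|\theta|^2$. Equivalently, the symmetric matrices $H_i=\E[Y_i\,Y\otimes Y]$ satisfy $\sum_iH_i^2\le8\,\Id$.
\end{thm}

\begin{thm}[Harg\'e \cite{H}]\label{thm:Harge}
Let $Q>0$, and let $\nu$ be a probability measure with barycenter $a$ whose density is $e^{-\scalar{Qx,x}/2}$ times a log-concave function. Then $\int\Phi(x-a)\,d\nu(x)\le\E\Phi(Q^{-1/2}G)$ for every convex $\Phi:\R^n\to\R$.
\end{thm}

The third is Eldan's construction \cite{E}; see also \cite{EL}. Let $\mu$ be isotropic, log-concave and compactly supported. There is a continuous process of probability measures
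\[
d\mu_t(x)\propto\exp\big(\scalar{c_t,x}-\tfrac12\scalar{Q_tx,x}\big)\,d\mu(x),\qquad t\ge0,
\]
adapted to a Brownian motion $W$ in $\R^n$, with $\mu_0=\mu$ and $\E\mu_t=\mu$. The barycenter $a_t$ and the covariance $A_t>0$ of $\mu_t$ satisfy
\begin{equation}\label{eq:SL}
Q_t=\int_0^tA_s^{-1}ds,\qquad a_t=\int_0^tA_s^{1/2}dW_s,
\end{equation}
\begin{equation}\label{eq:dA}
dA_t=A_t^{1/2}\Big(\sum_iH_{i,t}\,dW_{i,t}-\Id\,dt\Big)A_t^{1/2}.
\end{equation}
Here $H_{i,t}$ are the matrices of Theorem \ref{thm:Letwin} for the image of $\mu_t$ under $x\mapsto A_t^{-1/2}(x-a_t)$. In particular, $\sum_iH_{i,t}^2\le8\,\Id$.

\section{Proofs}

We start with the estimate on the overlap of independent copies. It involves no trace, and hence no dimensional factor. The word-by-word argument is in the spirit of Buchholz's proof of the operator Khintchine inequality \cite{Bu}.

\begin{prop}\label{prop:Poisson}
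Let $\Sigma_1,\dots,\Sigma_m$ be independent random symmetric operators on $F$ with $0\le\Sigma_i\le\Id$ and $\E\Sigma_i\le\delta\,\Id$. Then for $\theta\ge0$,
\[
\E\exp\Big(\theta\sum_i\Sigma_i\Big)\le\exp\big(m\delta(e^\theta-1)\big)\,\Id .
\]
\end{prop}

\begin{proof}
We first show that if the word $i_1,\dots,i_j$ has $b$ distinct letters, then
\begin{equation}\label{eq:word}
\norm{\E[\Sigma_{i_1}\cdots\Sigma_{i_j}]}_{op}\le\delta^b .
\end{equation}
Realize the $\Sigma_i$ on a product probability space $\Omega$, and view them as multiplication operators on $L^2(\Omega;F)$. Let $\mathsf E_i$ be the orthogonal projection that integrates out the $i$-th variable. It commutes with $\mathsf E_l$ and $\Sigma_l$ for $l\ne i$, and
\[
\norm{\mathsf E_i\Sigma_i\mathsf E_i}\le\delta,\qquad\norm{\mathsf E_i\Sigma_i}^2=\norm{\Sigma_i\mathsf E_i}^2=\norm{\mathsf E_i\Sigma_i^2\mathsf E_i}\le\delta .
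\]
The left side of \eqref{eq:word} is the norm of $(\prod_i\mathsf E_i)\Sigma_{i_1}\cdots\Sigma_{i_j}(\prod_i\mathsf E_i)$. For each letter $i$ of the word, move the left copy of $\mathsf E_i$ up to the first occurrence of $\Sigma_i$, and the right copy up to the last occurrence. A letter occurring once contributes a factor of norm at most $\delta$. Any other letter contributes two factors of norm at most $\sqrt\delta$. The remaining factors are contractions, and \eqref{eq:word} follows.

Group the words according to the partition $\pi$ of $\{1,\dots,j\}$ that they induce. This gives
\[
\Big\|\E\Big(\sum_i\Sigma_i\Big)^j\Big\|_{op}\le\sum_\pi(m\delta)^{|\pi|},
\]
where $|\pi|$ is the number of blocks. The right side is the $j$-th moment of a Poisson variable with mean $m\delta$. Summing the exponential series completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sparse}}

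Put $\ell=\E\norm{G_F}$ and $r=r(F)$. Let $\phi(\delta)$ be the supremum of $\E\norm{I(U)}$ over all step processes satisfying the hypotheses, on all filtered spaces and for all $N$. We prove that
\begin{equation}\label{eq:phi}
\phi(\delta)\le10\,\delta^{1/(2r)}\ell .
\end{equation}
Lemma \ref{lem:replace} gives $\phi(\delta)\le\ell$, which settles the case $\delta\ge16^{-r}$. Since $\E|I(U)|^2\le\delta\dim F$ and $r\ge1$, the quantity
\[
\Lambda:=\sup_{0<\delta\le16^{-r}}\delta^{-1/(2r)}\phi(\delta)
\]
is finite. It remains to show that $\Lambda\le10\ell$.

Fix $\delta\le16^{-r}$ and a process $U$ as in the hypotheses. Multiplying $U$ by an independent random sign, known at time $0$, we may assume that $I(U)$ is symmetric. Let $m=\lceil\delta^{-1/2}\rceil$, and take $m$ independent copies $(U^i,W^i)$. Then $\bar U=(U^1,\dots,U^m)$ is a step process into $F$, driven by $(W^1,\dots,W^m)$, and $I(\bar U)=\sum_iI(U^i)$. By Lemma \ref{lem:growth},
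\begin{equation}\label{eq:copies}
\E\norm{I(U)}\le2\delta^{1/(2r)}\,\E\norm{I(\bar U)} .
\end{equation}

Let $\Sigma_s=\bar U_s\bar U_s^*=\sum_iU^i_s(U^i_s)^*$. Proposition \ref{prop:Poisson} with $e^\theta=\delta^{-1/2}$ gives $\E\,\delta^{-\Sigma_s/2}\le e^2\,\Id$. Let $P_{1,s}$ be the spectral projection of $\Sigma_s$ for $[0,16]$. For $l\ge2$, let $P_{l,s}$ be its spectral projection for $(4^l,4^{l+1}]$. As $\Sigma_s\le m\,\Id$, only finitely many $l$ occur. For $l\ge2$ we have, using $\delta\le1/16$,
\[
(P_{l,s}\bar U_s)(P_{l,s}\bar U_s)^*\le4^{l+1}P_{l,s},\qquad\E P_{l,s}\le e^2\delta^{4^l/2}\,\Id\le\delta^{4^{l-1}}\Id .
\]
So $2^{-l-1}P_l\bar U$ satisfies the hypotheses of the theorem with parameter $\delta^{4^{l-1}}$. Applying Lemma \ref{lem:replace} to $P_1\bar U$, and using $\delta^{1/(2r)}\le1/4$, we get
\[
\E\norm{I(\bar U)}\le4\ell+\sum_{l\ge2}2^{l+1}\phi\big(\delta^{4^{l-1}}\big)\le4\ell+\Lambda\sum_{l\ge2}2^{l+1}4^{-4^{l-1}}\le4\ell+\frac\Lambda{16}.
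\]
Together with \eqref{eq:copies}, this gives $\Lambda\le8\ell+\Lambda/8$. Hence $\Lambda\le10\ell$. \qed

\subsection{Comparison of Martingales with Gaussians}

To apply Theorem \ref{thm:sparse} we need bounds on matrix expectations in every direction, and not only on their traces. We obtain them from weighted trace moments. For a random linear map $U:\R^N\to F$ and $p>2$, define
\[
[U]_p:=\sup\Big\{\big(\E\norm{SU}_p^p\big)^{1/p}\;;\;S:F\to F\text{ deterministic},\ \norm S_p\le1\Big\}.
\]

\begin{lem}\label{lem:split}
If $[U]_p\le1$ and $\lambda>0$, then $U=V+R$, where $V$ is a Borel function of $U$ and
\[
\norm V_{op}\le\lambda\quad\text{a.s.},\qquad\E RR^*\le2\lambda^{2-p}\,\Id .
\]
\end{lem}

\begin{proof}
Call $V$ admissible if it is a Borel function of $U$ with $\norm V_{op}\le\lambda$. We first fix a deterministic $D>0$ with $\tr D=1$, and find an admissible $V$ for which $R=U-V$ satisfies
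\begin{equation}\label{eq:oneD}
\E\tr(DRR^*)\le\lambda^{2-p}.
\end{equation}
Let $J=D^{1/2}(UU^*-\lambda^2\Id)D^{1/2}$, let $J_+$ be its positive part, and put $Z=D^{-1/2}J_+D^{-1/2}$. Then $Z\ge0$ and $UU^*\le\lambda^2\Id+Z$. Set
\[
V=\lambda^2(\lambda^2\Id+Z)^{-1}U,\qquad R=Z(\lambda^2\Id+Z)^{-1}U .
\]
We have $VV^*\le\lambda^4(\lambda^2\Id+Z)^{-1}\le\lambda^2\Id$ and $RR^*\le Z^2(\lambda^2\Id+Z)^{-1}\le Z$. So $V$ is admissible and $\tr(DRR^*)\le\tr J_+$.

The bound we need on $\tr J_+$ is a simple instance of the monotonicity of the sandwiched R\'enyi divergence \cite{Be,FL}, and we prove it directly. Let $\alpha=p/2$ and $1/\alpha+1/\beta=1$. Let $P$ be the orthogonal projection onto the range of $J_+$, and let $(v_i)$ be an orthonormal basis of that range diagonalizing $PD^{1/\beta}P$. By Jensen's inequality,
\[
\big\|D^{\frac1{2\beta}}PD^{\frac1{2\beta}}\big\|_\beta^\beta=\big\|PD^{1/\beta}P\big\|_\beta^\beta=\sum_i\big\langle D^{1/\beta}v_i,v_i\big\rangle^\beta\le\tr(PD).
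\]
Write $D^{1/2}=D^{1/(2\beta)}D^{1/p}$. The inequalities of H\"older and Young give
\begin{align*}
\tr J_+&=\tr(PD^{1/2}UU^*D^{1/2})-\lambda^2\tr(PD)\\
&\le\big\|D^{1/p}U\big\|_p^2\,(\tr PD)^{1/\beta}-\lambda^2\tr(PD)\le\lambda^{2-p}\big\|D^{1/p}U\big\|_p^p .
\end{align*}
Since $\|D^{1/p}\|_p=1$, taking expectations proves \eqref{eq:oneD}.

Now let $\mathcal C$ be the set of symmetric matrices $H$ with $H\ge\E(U-V)(U-V)^*$ for some admissible $V$. It is convex, because the admissible $V$ form a convex set and $R\mapsto RR^*$ is matrix convex. Suppose that $\mathcal C$ misses the open convex set $\{H<2\lambda^{2-p}\Id\}$. By separation, there is $D_0\ge0$ with $\tr D_0=1$ and $\tr(D_0H)\ge2\lambda^{2-p}$ on $\mathcal C$. But \eqref{eq:oneD} with $D=\frac23D_0+\frac1{3\dim F}\Id$ yields $H\in\mathcal C$ with $\tr(D_0H)\le\frac32\lambda^{2-p}$, a contradiction.
\end{proof}

\begin{prop}\label{prop:mart}
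Let $\norm\cdot$ be a norm on $\R^n$, let $F$ be a non-zero subspace, and let $p\ge16\,r(F)$.
\begin{enumerate}
\item[(a)] If $U$ is a step process into $F$ with $[U_s]_p\le1$ for all $s$, then $\E\norm{I(U)}\le32\,\E\norm{G_F}$.
\item[(b)] Let $U$ be a step process of invertible $n\times n$ matrices. If the maps $P_F(U_s^*)^{-1}:\R^n\to F$ satisfy $[P_F(U_s^*)^{-1}]_p\le1$ for all $s$, then $\E\norm{G_F}\le4\,\E\norm{I(U)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\ell=\E\norm{G_F}$ and $r=r(F)$. We apply Lemma \ref{lem:split} separately on each interval of the partition. The resulting pieces are Borel functions of $U_s$, so they are again step processes. We suppress the index $s$.

(a) For $l\ge0$, decompose $U=V_l+R_l$ with $\lambda=2^l$. Since $R_l\to0$ in $L^2$, we have
\[
I(U)=I(V_0)+\sum_{l\ge0}I(\Delta_l)\quad\text{in }L^2,\qquad\Delta_l:=V_{l+1}-V_l=R_l-R_{l+1}.
\]
The two expressions for $\Delta_l$ give $\norm{\Delta_l}_{op}\le3\cdot2^l$ and $\E\Delta_l\Delta_l^*\le8\cdot2^{l(2-p)}\Id$. So \eqref{eq:phi} applies to $\Delta_l/(3\cdot2^l)$ with $\delta=2^{-lp}$. Using Lemma \ref{lem:replace} for $V_0$, we obtain
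\[
\E\norm{I(U)}\le\ell+30\ell\sum_{l\ge0}2^l\,2^{-lp/(2r)}\le\ell+30\ell\sum_{l\ge0}2^{-7l}\le32\ell .
\]

(b) Decompose $P_F(U^*)^{-1}=V+R$ with $\lambda=2$. Let $\Pi$ be the spectral projection of $RR^*$ for $(1,\infty)$. Its range lies in $F$, and $\E\Pi\le2^{3-p}P_F$. Put $\Pi'=P_F-\Pi$. Then $\norm{\Pi'(V+R)}_{op}\le3$, so for $y\in\R^n$,
\[
|\Pi'y|=|\Pi'(V+R)U^*y|\le3|U^*y| .
\]
Therefore $P_F=\Pi'+\Pi\le9UU^*+\Pi$. Let $W'$ be an independent Brownian motion in $F$. Apply Lemma \ref{lem:replace} to the step process $(3U,\Pi)$ into $\R^n$, driven by $(W,W')$, and then apply \eqref{eq:phi} in $F$:
\begin{equation}\label{eq:absorb}
\ell\le3\,\E\norm{I(U)}+\E\Big\|\int_0^1\Pi_s\,dW'_s\Big\|\le3\,\E\norm{I(U)}+10\cdot2^{\frac{3-p}{2r}}\ell .
\end{equation}
Since $p-3\ge13r$, the last term is at most $\ell/8$, and (b) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $\mu$ is compactly supported. Indeed, condition $\mu$ on a large ball and make it isotropic again; the affine maps involved tend to the identity, and the first moments converge. Consider the process \eqref{eq:SL}--\eqref{eq:dA}.

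\begin{lem}\label{lem:cov}
For every even integer $p\ge4$ and $0\le t\le1/(4p)$, we have $[A_t^{1/2}]_p\le2$ and $[A_t^{-1/2}]_p\le2$.
\end{lem}

\begin{proof}
By \eqref{eq:dA} and It\^o's formula for the inverse,
\[
d(A^{\pm1})=A^{\pm1/2}\Big(\pm\sum_iH_i\,dW_i+\Gamma_\pm\,dt\Big)A^{\pm1/2},
\]
where $\Gamma_+=-\Id$ and $\Gamma_-=\Id+\sum_iH_i^2$. In both cases $\Gamma_\pm\le9\,\Id$.

Fix a deterministic matrix $S$, and put $\alpha=p/2$, $T=SA^{\pm1/2}$ and $B=T^*T$. Then $\norm T_p^p=\tr(SA^{\pm1}S^*)^\alpha=\tr B^\alpha$. By It\^o's formula, the drift of $\tr(SA^{\pm1}S^*)^\alpha$ equals
\[
\alpha\tr(B^\alpha\Gamma_\pm)+\frac\alpha2\sum_i\sum_{j=1}^{\alpha-1}\tr(B^jH_iB^{\alpha-j}H_i).
\]
The arithmetic-geometric means inequality, applied in an eigenbasis of $B$, gives $\tr(B^jH_iB^{\alpha-j}H_i)\le\tr(B^\alpha H_i^2)$. The drift is therefore at most
\[
\big(9\alpha+4\alpha(\alpha-1)\big)\tr B^\alpha\le9\alpha^2\tr B^\alpha .
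\]
Thus $e^{-9\alpha^2t}\|SA_t^{\pm1/2}\|_p^p$ is a non-negative local supermartingale, and its expectation is at most its initial value $\norm S_p^p$. This gives $[A_t^{\pm1/2}]_p\le e^{9pt/4}\le e^{9/16}<2$.
\end{proof}

Let $F$ be a non-zero subspace, let $p$ be the least even integer with $p\ge16\,r(F)$, and put $\tau=1/(4p)$. Then $1/\tau\le Cq(F)$. By Brownian scaling,
\[
\tau^{-1/2}a_\tau=\int_0^1A_{\tau s}^{1/2}\,d\widetilde W_s
\]
for a Brownian motion $\widetilde W$. The integrand is bounded and continuous, so it is the $L^2$-limit of the step processes $A^{1/2}_{\tau\lfloor js\rfloor/j}$ as $j\to\infty$. We apply Proposition \ref{prop:mart} to these processes and pass to the limit.

\emph{Lower bounds.} Since $\norm{SP_F}_p=\norm S_p$ for $S:F\to F$, Lemma \ref{lem:cov} gives $[P_FA_t^{-1/2}]_p\le2$ for $t\le\tau$. Part (b), applied with $U=2A^{1/2}$, yields
\[
\E\norm{G_F}\le8\tau^{-1/2}\,\E\norm{a_\tau}\le8\tau^{-1/2}\int\norm x\,d\mu(x).
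\]
The last step uses Jensen's inequality and $\E\mu_\tau=\mu$. This proves \eqref{eq:mainF}, and with $F=\R^n$ the left inequality in \eqref{eq:main}.

\emph{Upper bound.} Take $F=\R^n$. By the triangle inequality and Theorem \ref{thm:Harge},
\[
\int\norm x\,d\mu\le\E\norm{a_\tau}+\E\int\norm{x-a_\tau}\,d\mu_\tau\le\E\norm{a_\tau}+\E\big\|Q_\tau^{-1/2}G\big\| ,
\]
where $G$ is independent of $W$. Part (a), applied with $U=A^{1/2}/2$, gives $\E\norm{a_\tau}\le64\sqrt\tau\,\E\norm G$.

For the second term, operator convexity of the inverse and \eqref{eq:SL} give
\[
Q_\tau^{-1}\le\tau^{-2}\int_0^\tau A_s\,ds .
\]
Let $W'$ be a Brownian motion in $\R^n$ independent of $W$. Conditionally on $W$, the vector $\tau^{-1}\int_0^\tau A_s^{1/2}dW'_s$ is Gaussian with the covariance on the right. Using part (a) once more, now with $W'$ as the driving motion in the joint filtration, we get
\[
\E\big\|Q_\tau^{-1/2}G\big\|\le\tau^{-1}\,\E\Big\|\int_0^\tau A_s^{1/2}dW'_s\Big\|\le64\,\tau^{-1/2}\,\E\norm G .
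\]
This proves the right inequality in \eqref{eq:main}. \qed

\subsection{Proof of Theorems \ref{thm:M} and \ref{thm:F}}

It suffices to prove Theorem \ref{thm:F}. Replace $K$ by $K/L_K$, so that a uniform random point $\xi$ of $K$ is isotropic. As $\E|G_F|\simeq\sqrt d$, we must show that
\begin{equation}\label{eq:goal}
\E\norm{G_F}_K\le C\sqrt{q(X_{K\cap F})},\qquad w:=\E h_K(G_F)\le Cn\sqrt{q(X_{P_FK}^*)} .
\end{equation}
The first bound follows from \eqref{eq:mainF}, since $\norm\xi_K\le1$.

For the second we use Bizeul's heat-flow inequality \cite{B}, whose proof extends to subspaces as follows. Let $h$ be the restriction of $h_K$ to $F$; this is the norm of $X_{P_FK}^*$. Choose a Borel map $\sigma:F\to K$ with $\scalar{\sigma(y),y}=h(y)$. Then $P_F\sigma=\nabla h$ almost everywhere. For $t>0$, put
\[
h_t(y)=\E h(y+\sqrt t\,G_F),\qquad\Psi_t(x)=\E\sigma(P_Fx+\sqrt t\,G_F).
\]
The field $\Psi_t$ is smooth, takes values in $K$, and satisfies $\operatorname{div}\Psi_t(x)=(\Delta h_t)(P_Fx)$. If $\nu$ is the outer unit normal to $\partial K$, the divergence theorem gives
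\[
\int_K(\Delta h_t)(P_Fx)\,dx=\int_{\partial K}\scalar{\Psi_t,\nu}\le\int_{\partial K}\scalar{x,\nu}=n\,\mathrm{Vol}(K).
\]
Hence $\frac d{dt}\E h_t(P_F\xi)\le n/2$. Since $\xi$ is centered, Jensen's inequality yields
\[
\sqrt t\,w\le\E h_t(P_F\xi)\le\E h(P_F\xi)+nt/2 .
\]
Taking $t=w^2/n^2$, we get $w^2\le2n\,\E h(P_F\xi)$. The vector $P_F\xi$ is isotropic and log-concave in $F$, so $\E h(P_F\xi)\le C\sqrt{q(X_{P_FK}^*)}\,w$ by Theorem \ref{thm:main}. This proves \eqref{eq:goal}. \qed

\subsection{Proof of Theorem \ref{thm:comp}}

We combine Theorem \ref{thm:M} with the random projection method of \cite{FT}. Put the unit ball of $X$ in isotropic position, and write $\ell=\E\norm G$ and $\ell^*=\E\norm G_*$. Then $\ell\ell^*\le Cn\sqrt{q(X)q(X^*)}$. Let $r=\max(r(X),r(X^*))\le C\bar q$ and $d_0=n^{1/(2r)}\le\sqrt n$.

Choose orthonormal vectors $e_1,e_2,\dots$ successively, each maximizing $\norm\cdot$ on the unit sphere of the orthogonal complement of its predecessors. Let $m=\lceil n/4\rceil$. Apply \eqref{eq:phi} to the constant process $U=e_j\otimes e_j$, where $j$ is uniform in $\{1,\dots,m\}$ and known at time $0$. This gives
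\[
\sqrt{2/\pi}\,\norm{e_m}\le10\,m^{-1/(2r)}\ell .
\]
So $\norm x\le C\ell|x|/d_0$ on a subspace of codimension at most $n/4$. The same argument applies to the dual norm. Intersecting the two subspaces, we find $F$ with $\dim F\ge n/2$ and
\[
\norm x\le C\ell|x|/d_0,\qquad\norm x_*\le C\ell^*|x|/d_0\qquad(x\in F).
\]

Let $d=\lfloor c_0d_0\rfloor$, where $c_0$ is a small universal constant. If $d=0$, any line in $X$ proves the first assertion. Otherwise, let $\Gamma:\R^d\to F$ be a standard Gaussian operator. By Chevet's inequality and a direct computation,
\[
\E\|\Gamma:\ell_2^d\to X\|\le C\ell,\quad\E\|\Gamma:\ell_2^d\to X^*\|\le C\ell^*,\quad\E\Big\|\frac{\Gamma^*\Gamma}{\dim F}-\Id\Big\|_2^2=\frac{d(d+1)}{\dim F}\le4c_0^2 .
\]
By Markov's inequality, some realization has the first two norms bounded by $C'\ell$ and $C'\ell^*$, and satisfies $\Gamma^*\Gamma\ge\frac n4\Id$. The map $v=(\Gamma^*\Gamma)^{-1}\Gamma^*:X\to\ell_2^d$ then satisfies $v\Gamma=\Id$ and
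\[
\norm v\,\|\Gamma:\ell_2^d\to X\|\le C\ell\ell^*/n\le C'\sqrt{q(X)q(X^*)}=:\kappa .
\]
Thus the range of $\Gamma$ is $\kappa$-Euclidean, and each of its subspaces $\Gamma H$ is $\kappa$-complemented in $X$, by the projection $\Gamma P_Hv$. By the Dvoretzky--Milman theorem, one of these subspaces is $2$-Euclidean of dimension at least $cd/\kappa^2\ge c'd_0/\bar q^{\,2}$.

If $d_0\ge\bar q^{\,4}$, this dimension is at least $c'\sqrt{d_0}$. If $d_0<\bar q^{\,4}$, we argue differently. Since $\bar q\le1+\log n$, Dvoretzky's theorem gives a $2$-Euclidean subspace of $X$ of dimension between $c\bar q$ and $\bar q$. It is $\sqrt{\bar q}$-complemented by the Kadec--Snobar theorem. In both cases the dimension is at least $cd_0^{1/4}\ge cn^{c/\bar q}$, which proves the first assertion.

Finally, if $k(X)\ge k$ or $k(X^*)\ge k$, the Hahn--Banach theorem shows that the identity of $\ell_\infty^k$ factors through $X$ or $X^*$ with constant $2$. After dualizing in the second case, this is alternative 1. Otherwise $\bar q\le1+\log k$, and alternative 2 holds. \qed

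\subsection{Proof of Theorem \ref{thm:vr}}

Write $X=X_K$, where the uniform measure on $K$ is isotropic, and put $B=C_2^\gamma(X)$. Testing the cotype inequality on a copy of $\ell_\infty^k$ gives $k\le CB^2\log(1+k)$. Hence $q(X)\le C\log(2B)$.

If $\sum x_i\otimes x_i\le\Id$, then Kahane's inequality and \eqref{eq:goal} give
\[
\sum\norm{x_i}^2\le B^2\,\E\Big\|\sum g_ix_i\Big\|^2\le B^2\,\E\norm G^2\le CB^2q(X).
\]
This bounds the $2$-summing norm of the identity map $\ell_2^n\to X$. By Pietsch's theorem, there is $D>0$ with $\tr D\le CB^2q(X)$ and $\norm x^2\le\scalar{Dx,x}$ for all $x$. The ellipsoid $\{\scalar{Dx,x}\le1\}$ lies in $K$, and its volume is that of a ball of radius $(\det D)^{-1/(2n)}\ge\sqrt{n/\tr D}$. On the other hand, balls minimize the second moment among bodies of given volume, so $\mathrm{Vol}(K)\le\mathrm{Vol}(\sqrt{n+2}\,B_2^n)$. Therefore $\mathrm{vr}(X)\le CB\sqrt{q(X)}$, as required.

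For sharpness, recall that $\mathrm{vr}(\ell_\infty^n)\simeq\sqrt n$. It remains to check the known bound $C_2^\gamma(\ell_\infty^n)^2\le Cn/\log(1+n)$. Suppose $\E\norm{\sum g_ix_i}_\infty=1$. Sort the vectors into classes $I_1,\dots,I_n$ according to a coordinate at which their norm is attained, and put $s_j^2=\sum_{i\in I_j}\norm{x_i}_\infty^2$. The Gaussian sums over the classes are independent and symmetric, and the $j$-th coordinate of the $j$-th sum has variance $s_j^2$. So $\E\max_js_j|g_j|\le1$. Hence the $j$-th largest of the $s_j^2$ is at most $C/\log(1+j)$, and $\sum s_j^2\le Cn/\log(1+n)$. \qed

\section{Concluding Remarks}

\subsection{Comparison with the $K$-Convexity Constant}\label{sec:Kconv}

The following interpolation example shows that $\Rad(X)$ can be exponentially larger than our bound on $MM^*$. Let $\Omega=\{-1,1\}^m$, and define spaces $X_0$ and $X_1$ by the following norms on $\mathbb C^\Omega$:
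\[
\norm f_{X_0}=\sum_y|f(y)|,\qquad\norm f_{X_1}=\max_{z\in\Omega}\max\Big\{|f(z)|,\Big|\sum_yf(y)\operatorname{sgn}\scalar{y,z}\Big|\Big\}.
\]
Let $X$ be the complex interpolation space $[X_0,X_1]_{1/2}$, regarded as a real space. Then $\norm f_{X_1}\le\norm f_X\le\norm f_{X_0}$.

The $X$-valued function $x\mapsto1_{\{x\}}$ on $\Omega$ is bounded by one. The value of its Rademacher projection at $x$ is the function $y\mapsto2^{-m}\scalar{x,y}$, whose $X_1$-norm is at least $c\sqrt m$ (take $z=x$). So $\Rad(X)\ge c\sqrt m$.

Both $X_1$ and $X_0^*$ embed isometrically in complex $\ell_\infty^{2^{m+1}}$, so their type $2$ constants are at most $C\sqrt m$. By interpolation, $X$ and $X^*$ have type $4/3$ with constant $Cm^{1/4}$. A $2$-isomorphic copy of $\ell_\infty^k$ in one of these spaces gives such a copy of $\ell_1^k$ in the other, which forces $k\le Cm$. Thus $\bar q\le C+\log m$ and $\Rad(X)\ge ce^{\bar q/2}$. These conclusions persist for $X\oplus_2\ell_\infty^m$, for which in addition $\bar q\ge\log m$.

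\subsection{Non-Symmetric Bodies}

Theorem \ref{thm:M} holds for every isotropic convex body $K$, with $q(X_{K-K}^*)$ in the bound on $M^*(K)$ and $q(X_{K\cap-K})$ in the bound on $M(K)$. For the first, the heat-flow argument uses only that $K$ is centered, while $h_K\le h_{K-K}$ and $\E h_{K-K}(G)=2\,\E h_K(G)$. For the second, run \eqref{eq:absorb} with the gauge of $K$, and estimate the error term in the norm of $K\cap-K$. That term is at most $\frac18\E\norm G_{K\cap-K}\le\frac14\E\norm G_K$, so it can still be absorbed.

\subsection{The Remaining Gap}

The constant $C\sqrt{q(X)q(X^*)}$ in Theorem \ref{thm:comp} has the right order for $\ell_a^n$ with $a\ge2$ fixed and $n$ large. So the factor $\log k$ in alternative 2 cannot be replaced by anything smaller than $c\sqrt{\log k}$. We do not determine the correct power here. Any improvement along these lines would have to use a different position, since our $MM^*$ estimate is sharp in the isotropic one.

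\begin{thebibliography}{99}
\small
\bibitem{AM} N. Alon and V. D. Milman, Embedding of $\ell_\infty^k$ in finite dimensional Banach spaces, \emph{Israel J. Math.} 45 (1983).
\bibitem{AGM} S. Artstein-Avidan, A. Giannopoulos and V. D. Milman, \emph{Asymptotic Geometric Analysis, Part I}, Amer. Math. Soc., 2015.
\bibitem{Be} S. Beigi, Sandwiched R\'enyi divergence satisfies data processing inequality, \emph{J. Math. Phys.} 54 (2013).
\bibitem{B} P. Bizeul, Optimal $MM^*$ bounds for convex bodies, arXiv:2607.29458.
\bibitem{BK} P. Bizeul and B. Klartag, Distances between non-symmetric convex bodies: optimal bounds up to polylog, arXiv:2510.20511.
\bibitem{BM} J. Bourgain and V. D. Milman, New volume ratio properties for convex symmetric bodies in $\R^n$, \emph{Invent. Math.} 88 (1987).
\bibitem{BP} S. Brazitikos and C. Pandis, Geometric bounds for the mean gauge and the mean width in isotropic position, arXiv:2608.07216.
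\bibitem{Bu} A. Buchholz, Operator Khintchine inequality in non-commutative probability, \emph{Math. Ann.} 319 (2001).
\bibitem{CK} Y. Chen and B. Klartag, Digesting the proof of the sharp thin-shell inequality, arXiv:2607.23307.
\bibitem{E} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{EL} R. Eldan and J. Lehec, Bounding the norm of a log-concave vector via thin-shell estimates, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, Springer, 2014.
\bibitem{FT} T. Figiel and N. Tomczak-Jaegermann, Projections onto Hilbertian subspaces of Banach spaces, \emph{Israel J. Math.} 33 (1979).
\bibitem{FL} R. L. Frank and E. H. Lieb, Monotonicity of a relative R\'enyi entropy, \emph{J. Math. Phys.} 54 (2013).
\bibitem{H} G. Harg\'e, A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces, \emph{Probab. Theory Related Fields} 130 (2004).
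\bibitem{KL} B. Klartag and J. Lehec, Affirmative resolution of Bourgain's slicing problem using Guan's bound, \emph{Geom. Funct. Anal.} 35 (2025).
\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.
\bibitem{Le} B. Letwin, The KLS constant is $O(\log^{1/4}n)$, arXiv:2607.24164.
\bibitem{Li} J. Lindenstrauss, The geometric theory of the classical Banach spaces, \emph{Actes du Congr\`es International des Math\'ematiciens}, Nice, 1970.
\bibitem{MaP} B. Maurey and G. Pisier, S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach, \emph{Studia Math.} 58 (1976).
\bibitem{EM} E. Milman, On the mean-width of isotropic convex bodies and their associated $L_p$-centroid bodies, \emph{Int. Math. Res. Not.} (2015).
\bibitem{MiP} V. D. Milman and G. Pisier, Banach spaces with a weak cotype 2 property, \emph{Israel J. Math.} 54 (1986).
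\bibitem{OAI} OpenAI, The cotype--cotype conjecture under the approximation property, preprint, September 2026, github.com/openai/math.
\bibitem{PP} G. Paouris and R. Pathak, Optimal mean width and metric entropy estimates for convex bodies, arXiv:2607.29522.
\bibitem{P82} G. Pisier, Holomorphic semi-groups and the geometry of Banach spaces, \emph{Ann. of Math.} 115 (1982).
\bibitem{P83} G. Pisier, Counterexamples to a conjecture of Grothendieck, \emph{Acta Math.} 151 (1983).
\bibitem{PisierBook} G. Pisier, \emph{The Volume of Convex Bodies and Banach Space Geometry}, Cambridge Univ. Press, 1989.
\end{thebibliography}

\end{document}
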